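\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[linktocpage=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{question}[thm]{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathcal P}

\begin{document}

\title[Commensurability of graph manifolds]{The commensurability classification of graph manifolds, tree groups, and planar right-angled Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify graph manifolds, and their fundamental groups, up to commensurability. The complete invariant is a finite weighted graph which can be computed by linear programming. As applications we classify up to commensurability the right-angled Artin groups defined by trees, and the right-angled Coxeter groups of quadratic divergence defined by triangle-free planar graphs.
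\end{abstract}

\maketitle

\section*{Introduction}

In this paper we give a complete invariant for the commensurability class of a graph manifold. Graph manifold groups are basic examples of groups with quadratic divergence. Behrstock and Neumann classified them up to quasi-isometry \cite{BN}, and found that all closed graph manifolds lie in a single class. Commensurability is a much finer relation, and to our knowledge it has been determined only in special cases. We solve the following problems.

\begin{itemize}
\item Classify graph manifolds up to commensurability. Neumann treated the case of two Seifert pieces \cite{Neu1}.

\item Classify up to commensurability the right-angled Artin groups defined by trees. All trees of diameter at least three give quasi-isometric groups \cite{BN}. Casals-Ruiz, Kazachkov and Zakharov settled the trees of diameter four and the paths \cite{CKZ1,CKZ2}.

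\item Classify up to commensurability the right-angled Coxeter groups of quadratic divergence defined by triangle-free planar graphs. Behrstock asked for such a classification for arbitrary graphs \cite[Question~4.2]{Beh}. In the planar case the quasi-isometry classification is due to Nguyen and Tran \cite{NT}.
\end{itemize}

We attach to a graph manifold $M$ a finite weighted graph $G(M)$, and we show that every weighted graph $G$ has a unique smallest quotient $\min G$. The definitions are in Section~\ref{sec:construction}.

\begin{mainthm}
The assignment $M\mapsto \min G(M)$ induces a bijection from graph manifolds, up to orientation-preserving commensurability, to connected minimal weighted graphs with at least one edge, up to scaling. Given $G(M)$ and $G(M')$, one can decide in polynomial time whether $M$ and $M'$ are commensurable.
\end{mainthm}

For manifolds with boundary, commensurability of fundamental groups is a slightly different relation, which is classified in Theorem~\ref{thm:groups}. We do not treat manifolds with hyperbolic pieces, and Behrstock's question remains open for general graphs.

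The statement is modelled on Leighton's theorem \cite{Lei} and on the minimal bicolored graphs of \cite{BN}. Our weights are a rescaling of the entries of Neumann's decomposition matrix \cite{Neu1}. The idea of reducing commensurability to a linear system comes from \cite{CKZ1,CKZ2}, where such a system gives a necessary condition for trees. The use of stochastic matrices is borrowed from the theory of fractional graph isomorphism \cite{RSU}. The new ingredient is a notion of quotient in which the weights used for averaging are unknowns. It is flexible enough to be unaffected by finite covers, and it still determines a unique minimal object, from which common covers can be built.

\section{The construction}\label{sec:construction}

A \emph{weighted graph} $G=(V,K,Q)$ consists of a finite set $V$ of vertices, each colored black or white, and two symmetric rational matrices indexed by $V$. The matrix $K$ is non-negative. The matrix $Q$ is diagonal and vanishes at the black vertices. We regard $v$ and $w$ as adjacent if $K(v,w)>0$, so loops are allowed. For rational $\lambda>0$ we put $\lambda G=(V,\lambda K,\lambda Q)$, and we call any weighted graph isomorphic to some $\lambda G$ \emph{proportional} to $G$.

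A partition of $V$ into monochromatic classes is \emph{balanced} if there is a function $\theta\colon V\to(0,1]$, summing to $1$ on each class, with the following property. For $A\in\{K,Q\}$ and any classes $B,C$, the number
\begin{equation}\label{eq:balanced}
\bar A(C,B)=\sum_{w\in B}A(v,w)\,\theta(w)
\end{equation}
is the same for all $v\in C$. For $A=Q$ this says that $Q(v,v)\theta(v)$ is constant on each class.

Averaging \eqref{eq:balanced} over $C$ gives
\[
\bar A(C,B)=\sum_{v\in C,\ w\in B}\theta(v)A(v,w)\theta(w),
\]
so $\bar A$ is symmetric. It does not depend on $\theta$: if $\theta^*$ is another choice, then $\sum_{v\in C,\,w\in B}\theta^*(v)A(v,w)\theta(w)$ equals both $\bar A(C,B)$ and $\bar A^*(B,C)$. The conditions on $\theta$ are rational linear equations and strict inequalities, so $\theta$ may be taken rational. Hence the classes, with the matrices $\bar K$ and $\bar Q$, form a weighted graph. We call it a \emph{quotient} of $G$. Note that if two classes are adjacent, then every vertex of one has a neighbor in the other. A weighted graph is \emph{minimal} if its only balanced partition is the partition into singletons.

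A \emph{graph manifold} is a compact, connected, oriented, irreducible $3$--manifold with empty or toral boundary, whose geometric decomposition is non-trivial and has only Seifert pieces. Two manifolds are \emph{commensurable} if they have homeomorphic finite covers. Call a graph manifold \emph{standard} if it is decomposed along tori and each piece is a product $M_v=F_v\times S^1$, where $F_v$ is an orientable surface with $\chi(F_v)<0$. Every graph manifold has a finite standard cover in which each $F_v$ has positive genus; see \cite{LW,AFW}. A finite cover of a standard manifold is standard, and its pieces are the components of the preimages of the pieces.

Let $M$ be standard, and let $V$ be its set of pieces. Color $v$ black if $M_v$ meets $\partial M$, and white otherwise. Put $c_v=-\chi(F_v)$. Orient each $F_v$ and each fiber $f_v$ compatibly with the orientation of $M$. A torus of the decomposition, together with a choice of side, is a directed edge $e\colon v\to w$ of the dual graph; we write $\bar e$ for its reverse. The homology of this torus has a basis $s_e,f_v$, where $s_e$ is the oriented boundary circle of $F_v$. Write
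\[
f_w=p_es_e+q_ef_v .
\]
Then $p_e=p_{\bar e}\neq0$. The \emph{charge} of a white vertex is $k_v=\sum_e q_e/p_e$, summed over the edges leaving $v$. For black $v$ we put $k_v=0$.

A change of product structure on $M_v$ replaces $q_e$ by $q_e-p_eh_e$. The integers $h_e$ are arbitrary if $v$ is black, and are subject only to $\sum h_e=0$ if $v$ is white. So $k_v$ is well defined. It does not depend on the orientations of the fibers, and it changes sign with the orientation of $M$. We define $G(M)=(V,K,Q)$ by
\[
K(v,w)=\sum_{e\colon v\to w}\frac1{|p_e|\,c_vc_w},
\qquad
Q(v,v)=\frac{k_v}{c_v^2}.
\]
If $M$ is not standard, $G(M)$ denotes the weighted graph of any finite standard cover. We will see that $\min G(M)$ is independent of this choice up to scaling.

\section{Properties}

\subsection{Minimal quotients}

A non-negative matrix $R$ indexed by $V$ is \emph{admissible} if its columns sum to $1$, if $R(v,w)=0$ whenever $v$ and $w$ have different colors, and if
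\[
KR=R^{T}K,\qquad QR=R^{T}Q .
\]
The admissible matrices form a convex polytope containing the identity.

Given a partition into monochromatic classes and a positive function $\theta$ summing to $1$ on each class, put $\Pi(w,u)=\theta(w)$ if $w$ and $u$ lie in the same class, and $\Pi(w,u)=0$ otherwise. The entry $(A\Pi)(v,u)$ is the right side of \eqref{eq:balanced}, where $B$ is the class of $u$. It depends on $u$ only through its class. So if $A\Pi$ is symmetric, this entry depends on $v$ only through its class. Conversely, if \eqref{eq:balanced} holds, then $A\Pi$ is symmetric because $\bar A$ is. Thus $\theta$ balances the partition if and only if $\Pi$ is admissible.

\begin{lem}\label{lem:markov}
Let $R$ be admissible with positive diagonal. Suppose that $R$ is block diagonal with respect to a partition $\PP$, and that its blocks are irreducible. Then $\PP$ is balanced.
\end{lem}

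\begin{proof}
The relation $AR=R^TA$ gives $AR^n=(R^n)^TA$, so every power of $R$ is admissible. By the Perron--Frobenius theorem, $R^n$ converges to a block diagonal matrix, in each block of which all columns equal one positive probability vector. This limit is an admissible matrix of the form $\Pi$.
\end{proof}

\begin{prop}\label{prop:min}
Every weighted graph $G$ has a balanced partition which is coarser than all others. The corresponding quotient $\min G$ is minimal, and $\min\bar G=\min G$ for every quotient $\bar G$ of $G$.
\end{prop}

\begin{proof}
Let $\Pi_1,\Pi_2$ be admissible matrices coming from two balanced partitions. Lemma~\ref{lem:markov} applies to $(\Pi_1+\Pi_2)/2$, and shows that the join of the two partitions is balanced. So there is a coarsest balanced partition $\PP$. Let $\eta$ balance it, and let $A^{\min}$ denote the matrices of the quotient.

Let $\bar G$ be another quotient, with weights $\theta$. A balanced partition of $\bar G$ pulls back to a balanced partition of $G$ with the same quotient, by multiplying weights. It therefore suffices to show that $\PP$ descends to a balanced partition of $\bar G$. Give a vertex $\bar w$ of $\bar G$ the weight $\bar\eta(\bar w)=\sum_{w\in\bar w}\eta(w)$. Let $B,C$ be classes of $\PP$, and let $\bar v\subset C$ be a vertex of $\bar G$. By symmetry of $A$ and $\bar A$,
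\[
\sum_{\bar w\subset B}\bar A(\bar v,\bar w)\bar\eta(\bar w)
=\sum_{w\in B}\eta(w)\sum_{v\in\bar v}A(w,v)\theta(v)
=A^{\min}(C,B),
\]
as required. Taking $\bar G=\min G$ shows that $\min G$ is minimal.
\end{proof}

\begin{prop}\label{prop:alg}
The coarsest balanced partition can be computed in polynomial time. If $G$ and $G'$ are connected and have at least one edge, then $\min G$ and $\min G'$ are proportional if and only if some class of the coarsest balanced partition of $G\sqcup G'$ meets both graphs.
\end{prop}

\begin{proof}
Start with the partition by colors. Given the current partition, use linear programming to maximize each entry over the admissible matrices which are block diagonal for it. Average the maximizers together with the identity, obtaining a matrix $R$ of maximal support. Replace the partition by the strongly connected components of the support of $R$.

By induction, the current partition is always at least as coarse as the coarsest balanced one, because the matrix $\Pi$ of the latter has support inside that of $R$. The process stabilizes after at most $|V|$ rounds. At that point the partition is balanced, by Lemma~\ref{lem:markov}.

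Now suppose $G$ and $G'$ have quotients $H$ and $\lambda H$, with weights $\theta$ and $\theta'$. Choose $\alpha$ with $\alpha=(1-\alpha)\lambda$. The weights $\alpha\theta$ and $(1-\alpha)\theta'$ make $\alpha H$ a quotient of $G\sqcup G'$, with every class meeting both graphs.

Conversely, let $H$ be a quotient of $G\sqcup G'$ with a class meeting both graphs. Every adjacent class then meets both, and so by connectedness every class does. Let $\alpha_B$ be the total weight of the vertices of $G$ in the class $B$. Restricting and normalizing the weights gives a quotient of $G$ with entries $\bar A(C,B)/\alpha_B$. Since these entries are symmetric, $\alpha_B=\alpha_C$ for adjacent classes. So $\alpha_B=\alpha$ is constant, and $G$ and $G'$ have the quotients $H/\alpha$ and $H/(1-\alpha)$. Now apply Proposition~\ref{prop:min}.
\end{proof}

\subsection{Finite covers}

\begin{prop}\label{prop:cover}
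If $M$ is standard and $\tilde M\to M$ is a connected cover of degree $D$, then $G(M)/D$ is a quotient of $G(\tilde M)$. In particular, $\min G(\tilde M)=(\min G(M))/D$.
\end{prop}

\begin{proof}
Let $\tilde v$ be a piece lying over $v$. It has the same color as $v$. Let $a_{\tilde v}$ and $d_{\tilde v}$ be the degrees of the covering on its fiber and on its base, so that $c_{\tilde v}=d_{\tilde v}c_v$. Put $\theta(\tilde v)=a_{\tilde v}d_{\tilde v}/D$. These numbers sum to $1$ over the pieces above $v$.

Suppose the torus of $\tilde e\colon\tilde v\to\tilde w$ covers that of $e\colon v\to w$ with degree $\delta_{\tilde e}$. Its homology has index $\delta_{\tilde e}$, and its two fibers are $a_{\tilde v}f_v$ and $a_{\tilde w}f_w$. Hence
\begin{equation}\label{eq:p}
p_{\tilde e}=a_{\tilde v}a_{\tilde w}\,p_e/\delta_{\tilde e},
\end{equation}
and therefore
\[
\frac{\theta(\tilde w)}{|p_{\tilde e}|\,c_{\tilde v}c_{\tilde w}}
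=\frac{\delta_{\tilde e}}{a_{\tilde v}d_{\tilde v}}\cdot\frac1{D\,|p_e|\,c_vc_w}.
\]
The degrees $\delta_{\tilde e}$ of the lifts of $e$ at $\tilde v$ sum to $a_{\tilde v}d_{\tilde v}$. Summing over these lifts, and then over $e\colon v\to w$, gives \eqref{eq:balanced} with $\bar K=K/D$.

Now let $v$ be white, and write $s_{\tilde e}=b_{\tilde e}s_e+h_{\tilde e}f_v$. The $b_{\tilde e}$ for the lifts of a given $e$ at $\tilde v$ sum to $d_{\tilde v}$. The $h_{\tilde e}$ for all edges at $\tilde v$ sum to zero, since $\partial F_{\tilde v}$ is null-homologous in $M_v$. Comparing coefficients in
\[
a_{\tilde w}(p_es_e+q_ef_v)=p_{\tilde e}s_{\tilde e}+q_{\tilde e}a_{\tilde v}f_v
\]
gives $q_{\tilde e}/p_{\tilde e}=(b_{\tilde e}q_e/p_e-h_{\tilde e})/a_{\tilde v}$. Thus
\begin{equation}\label{eq:k}
k_{\tilde v}=d_{\tilde v}k_v/a_{\tilde v},
\end{equation}
which says that $Q(\tilde v,\tilde v)\theta(\tilde v)=Q(v,v)/D$.
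\end{proof}

Any two finite covers of a manifold have a common finite cover. So, up to scaling, $\min G(M)$ is well defined for every graph manifold, and it is an invariant of orientation-preserving commensurability.

\subsection{Common covers}

To prove that the invariant is complete we use the following fact about surfaces \cite[Lemma~3.2]{Neu2}. Let $F$ be a compact connected orientable surface of positive genus with boundary, and let $d\geq1$. For each boundary circle, prescribe a collection of positive degrees summing to $d$. Then $F$ has a connected $d$--fold cover with these boundary degrees if and only if the total number of prescribed circles is congruent to $d\chi(F)$ modulo $2$.

\begin{prop}\label{prop:common}
If $\min G(M)$ and $\min G(M')$ are proportional, then $M$ and $M'$ have finite covers related by an orientation-preserving homeomorphism.
\end{prop}

\begin{proof}
\emph{Step 1: normalization.} We are free to replace $M$ and $M'$ by finite covers. So assume that both are standard, with base surfaces of positive genus. The signs of the $p_e$ define a class in the first cohomology of the dual graph with $\Z/2$ coefficients, and this class vanishes in a cover of degree at most two. After passing to that cover and reorienting some fibers, we have $p_e>0$ for all $e$. By \eqref{eq:p}, this persists in further covers.

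Each manifold contains a non-separating torus, so it has connected covers of every degree. By Proposition~\ref{prop:cover} we may therefore assume that $\min G(M)$ and $\min G(M')$ are equal. Let $\bar K,\bar Q$ be their matrices, write $[v]$ for the image of a vertex, and let $\theta,\theta'$ be rational weights for the two quotients. For an edge $e\colon v\to w$ of either manifold put $K_e=1/(p_ec_vc_w)$.

\emph{Step 2: the degrees.} A \emph{node} is a pair $\nu=(v,v')$ of pieces of $M$ and $M'$ with $[v]=[v']$. For each node choose positive integers $a_\nu,a'_\nu$ such that the two numbers
\[
\frac{c_v\,\theta'(v')}{a_\nu}
\quad\text{and}\quad
\frac{c_{v'}\,\theta(v)}{a'_\nu}
\]
are equal, and call their common value $\gamma_\nu$. A \emph{link} from $\nu=(v,v')$ to a node $\omega=(w,w')$ is a pair of edges $e\colon v\to w$ and $e'\colon v'\to w'$. For a positive integer $D$, define
\[
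d_\nu=\frac{D\gamma_\nu}{c_v},\qquad
d'_\nu=\frac{D\gamma_\nu}{c_{v'}},\qquad
N(e,e')=\frac{D\,\gamma_\nu\gamma_\omega\,K_eK_{e'}}{\bar K([v],[w])}.
\]
The denominator in $N$ is positive since $K_e>0$, and $N(e,e')=N(\bar e,\bar e')$.

Fix an even integer $n$ which is at least the number of components of $\partial M$ and of $\partial M'$. Choose $D$ so large and divisible that all of $d_\nu$, $d'_\nu$ and $N(e,e')$ are even integers, that $d_\nu,d'_\nu\geq n$, and that $k_vd_\nu/a_\nu$ and $k_{v'}d'_\nu/a'_\nu$ are integers.

Since $a_\omega\gamma_\omega=c_w\theta'(w')$, we have
\[
N(e,e')\,a_\omega p_e=d_\nu\,\frac{K_{e'}\,\theta'(w')}{\bar K([v],[w])}.
\]
Fix $\nu$ and $e$, and sum over all edges $e'$ from $v'$ to a vertex in the class $[w]$. Equation \eqref{eq:balanced} for $M'$ gives the first identity below, and the second is symmetric:
\begin{equation}\label{eq:sum}
\sum_{e'}N(e,e')\,a_\omega p_e=d_\nu,
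\qquad
\sum_{e}N(e,e')\,a'_\omega p_{e'}=d'_\nu .
\end{equation}

\emph{Step 3: the covers.} For each node $\nu=(v,v')$ take a connected cover $F_\nu\to F_v$ of degree $d_\nu$ with the following boundary. For each link $(e,e')$ leaving $\nu$, there are $N(e,e')$ circles covering $s_e$ with degree $a_\omega p_e$; we label them by this link. If $v$ is black, the remaining boundary circles of $F_v$ have $n$ preimages in total. Such a cover exists by \eqref{eq:sum} and the fact quoted above, since $d_\nu$ and the number of circles are both even.

There is a homomorphism $h\colon\pi_1F_\nu\to\Z/a_\nu$ taking the value $a_\omega q_e$ on every circle labelled $(e,e')$. Indeed, if $v$ is black there is no obstruction, because $F_\nu$ has unlabelled boundary circles. If $v$ is white, we need the prescribed values to sum to zero. By \eqref{eq:sum} their sum is $k_vd_\nu$, which is divisible by $a_\nu$.

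Let $M_\nu\to F_v\times S^1$ be the cover corresponding to the subgroup
\[
\{(g,m)\in\pi_1F_\nu\times\Z : m\equiv h(g) \bmod a_\nu\}.
\]
This is an oriented circle bundle over $F_\nu$, hence a product, and its fiber has degree $a_\nu$. Over a circle labelled $(e,e')$ it has one boundary torus. The homology of this torus is generated by $a_\nu f_v$ and
\[
a_\omega p_es_e+a_\omega q_ef_v=a_\omega f_w .
\]
The tori of $M_\omega$ labelled $(\bar e,\bar e')$ correspond to the same lattice, and there are equally many of them. Match the two families by a bijection, and identify matched tori by isomorphisms of covering spaces. This produces a finite, possibly disconnected, cover $\tilde M\to M$.

Carry out the same construction for $M'$, using $a'_\nu$ and $d'_\nu$, the same labels, and the same matchings. We obtain a finite cover $\tilde M'\to M'$ with the same dual graph as $\tilde M$.

\emph{Step 4: the comparison.} The surfaces $F_\nu$ and $F'_\nu$ both have Euler characteristic $-D\gamma_\nu$. They have the same number of boundary circles with each label, and the same number of unlabelled circles. So there is an orientation-preserving homeomorphism between them which respects the identification of the dual graphs.

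By \eqref{eq:p}, every edge of $\tilde M$ and of $\tilde M'$ has $p=1$. Suppose $\nu$ is white. By \eqref{eq:k} and the identity $Q(v,v)\theta(v)=\bar Q([v],[v])$, its charge in $\tilde M$ is
\[
\frac{k_vd_\nu}{a_\nu}=\frac{D\,\gamma_\nu^2\,\bar Q([v],[v])}{\theta(v)\,\theta'(v')}.
\]
This expression is symmetric in $M$ and $M'$, so $\nu$ has the same charge in $\tilde M'$.

Since $p=1$ everywhere, a change of product structure can alter the integers $q$ at a piece arbitrarily, except that their sum is fixed when the piece is white. So we can choose product structures in which corresponding edges of $\tilde M$ and $\tilde M'$ have the same $q$. The product homeomorphisms $F_\nu\times S^1\to F'_\nu\times S^1$ then carry each of the two fibers on each gluing torus to its counterpart. These two fibers form a basis of homology. So the two homeomorphisms defined on each torus are isotopic, and the pieces can be assembled into an orientation-preserving homeomorphism $\tilde M\to\tilde M'$. Restrict it to a component.
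\end{proof}

\begin{prop}\label{prop:realize}
Every connected weighted graph with at least one edge is proportional to $G(M)$ for some standard graph manifold $M$.
\end{prop}

\begin{proof}
Choose a rational $\epsilon>0$ with $\epsilon\sum_wK(v,w)\leq 1/2$ for all $v$. Choose a positive even integer $c$ such that all entries of $\epsilon cK$ and $\epsilon cQ$ are even integers. Let $F_v$ be the orientable surface with Euler characteristic $-c$ that has $\epsilon cK(v,w)$ boundary circles assigned to each $w$, and two further circles if $v$ is black. It exists because the number of circles is even and at most $c+2$.

Glue the products $F_v\times S^1$ according to this assignment, with $p_e=1$ throughout. Any integers $q_e,q_{\bar e}$ can be prescribed, since the equations $f_w=s_e+q_ef_v$ and $f_v=s_{\bar e}+q_{\bar e}f_w$ define an orientation-reversing gluing. Choose them so that each white vertex has charge $\epsilon cQ(v,v)$. The result has weighted graph $(\epsilon/c)(V,K,Q)$.
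\end{proof}

\begin{proof}[Proof of the Main Theorem]
The map is well defined by Propositions~\ref{prop:min} and~\ref{prop:cover}, injective by Proposition~\ref{prop:common}, and surjective by Proposition~\ref{prop:realize}. The algorithm is Proposition~\ref{prop:alg}. To allow homeomorphisms which reverse orientation, run it a second time with $Q'$ replaced by $-Q'$.
\end{proof}

\subsection{Fundamental groups}

For a weighted graph $G$ with a black vertex, define $G^\pm$ by keeping the black vertices and replacing each white vertex $w$ by two white vertices $w_+,w_-$. For black $b,b'$ and white $w,w'$, the matrices of $G^\pm$ are
\begin{gather*}
K^\pm(b,b')=\tfrac12K(b,b'),\qquad K^\pm(b,w_\epsilon)=\tfrac12K(b,w),\\
K^\pm(w_\epsilon,w'_\epsilon)=K(w,w'),\qquad K^\pm(w_+,w'_-)=0,\qquad Q^\pm(w_\epsilon,w_\epsilon)=\epsilon\,Q(w,w).
\end{gather*}
If $Q=0$, then merging each pair $w_+,w_-$ shows that $G/2$ is a quotient of $G^\pm$.

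\begin{thm}\label{thm:groups}
Let $M$ and $M'$ be graph manifolds.
\begin{enumerate}
\item If $M$ is closed, then $\pi_1M$ and $\pi_1M'$ are commensurable if and only if $M$ and $M'$ are commensurable.
\item If both have boundary, then $\pi_1M$ and $\pi_1M'$ are commensurable if and only if $\min(G(M)^\pm)$ and $\min(G(M')^\pm)$ are proportional. When all charges vanish, the superscripts may be omitted.
\end{enumerate}
\end{thm}

\begin{proof}
We first determine how much of $G(M)$ can be read from the fundamental group of a standard manifold. The conjugates of the groups $\pi_1M_v$ are exactly the non-abelian centralizers of non-trivial elements \cite[\S2.5]{AFW}. Two of them are adjacent in the Bass--Serre tree exactly when they intersect in $\Z^2$. So the group determines the graph of groups, the fibers, and the numbers $c_v$ and $|p_e|$. It also determines the colors, because $v$ is white exactly when the circles $s_e$ are linearly dependent in $H_1(F_v;\Q)$.

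On a white piece, an isomorphism preserves the whole peripheral structure, so it is induced by a homeomorphism \cite{Wal}. This homeomorphism multiplies the charge by its degree. Adjacent white pieces have the same degree, since it can be read off on their common torus. Thus $\pi_1M$ determines $G(M)$ up to changing the sign of $Q$ on components of the white subgraph.

If $M$ is closed, every vertex is white and there is only one sign, so (1) follows from the Main Theorem. If $M$ has boundary, then $\pi_1M$ determines $G(M)^\pm$. Moreover, in the situation of Proposition~\ref{prop:cover}, the same weights $\theta$ make $G(M)^\pm/D$ a quotient of $G(\tilde M)^\pm$. This proves that the condition in (2) is necessary.

For sufficiency, assume that $M$ is standard with bases of positive genus. By the Main Theorem, it is enough to find a graph manifold $N$ with $G(N)=G(M)^\pm$ whose group has finite index in $\pi_1M$. In the interior of each black piece choose a non-separating vertical torus, and take the double cover of $M$ dual to their union. It is connected over each black piece, and trivial over the white pieces and the gluing tori. Call the two copies of the union of the white pieces $Y_+$ and $Y_-$.

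Form $N$ by regluing each torus between $Y_-$ and a black piece, composing the old gluing with the reflection $s_e\mapsto -s_e$, $f_v\mapsto f_v$ on the black side. The base of a black piece has a free boundary circle. It therefore deformation retracts to a graph in which each glued boundary circle is attached to the rest at a single point. Reflecting any of these circles is a homotopy equivalence, so the regluing does not change the fundamental group. The manifold $N$ is oriented by reversing the orientation of $Y_-$, which negates the charges there. The numbers $c_v$ have doubled at the black vertices and each torus has two lifts, so $G(N)=G(M)^\pm$.
\end{proof}

\section{Applications}

\subsection{Tree groups}

Let $T$ be a finite tree of diameter at least three, and let $A_T$ be its right-angled Artin group. This is the group of a standard graph manifold; see \cite{BN}. There is one piece for each vertex $v$ which is not a leaf. Its fiber is $v$, and its base is a planar surface with $\deg v+1$ boundary circles, of which $\deg v$ represent the neighbors of $v$. All pieces are black, and all gluings interchange base and fiber. So the weighted graph $G(T)$ is $T$ with its leaves removed, with all vertices black, $Q=0$, and
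\[
K(v,w)=\frac1{(\deg v-1)(\deg w-1)}
\]
on each edge. Here degrees are taken in $T$. Theorem~\ref{thm:groups} and Proposition~\ref{prop:alg} give the following.

\begin{cor}\label{cor:trees}
Let $T$ and $T'$ be trees of diameter at least three. Then $A_T$ and $A_{T'}$ are commensurable if and only if $\min G(T)$ and $\min G(T')$ are proportional. This can be decided in polynomial time.
\end{cor}

The remaining trees give $\Z$, $\Z^2$, and the products of $\Z$ with non-abelian free groups, which form three further commensurability classes.

\begin{exmp}
Let $T$ be the path with ten edges. Then $G(T)$ is a path on vertices $1,\dots,9$ with all weights equal to $1$. The partition
\[
\{2,4,6,8\},\qquad\{1,5,9\},\qquad\{3,7\}
\]
is balanced, with weights $\frac26,\frac16,\frac16,\frac26$ on the first class and uniform weights on the others. The quotient is a path whose two edges have weights $\frac13$ and $\frac12$. This is $G(T')$, where $T'$ is the tree of diameter four whose center has two neighbors, carrying three and two leaves. We recover one of the commensurabilities found in \cite{CKZ2}.
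\end{exmp}

\subsection{Recognizing right-angled Artin groups}

A graph manifold group is quasi-isometric to a right-angled Artin group exactly when all of its pieces are black \cite{BN}. Commensurability requires one further condition.

\begin{cor}\label{cor:raag}
The group of a graph manifold $M$ is commensurable to a right-angled Artin group if and only if all vertices of $\min G(M)$ are black and its underlying graph is a tree with at most one loop added.
\end{cor}

\begin{proof}
A right-angled Artin group commensurable to $\pi_1M$ is coherent \cite{Sco}, so its defining graph has no induced cycle of length at least four \cite{Dro}. The group is one-ended and contains no $\Z^3$, so the graph is a tree $T$. No finite-index subgroup of $\pi_1M$ has non-trivial center, so $T$ has diameter at least three. By Theorem~\ref{thm:groups}, $M$ has no white pieces, and $\min G(M)$ is proportional to a quotient of $G(T)$.

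Consider walks $v_0,v_1,\dots$ with $v_{i+1}\neq v_{i-1}$ for all $i$. Any such walk in the quotient lifts to such a walk in the finite tree $G(T)$, and so has bounded length. Hence the quotient has no cycle of length at least three, and has at most one loop.

Conversely, let $H$ be an all-black weighted tree with at least one edge. Working outward from a root, choose positive rationals $c_v$ with $K(v,w)=1/(c_vc_w)$ on each edge. Multiply them by a common factor so that they become integers with $c_v\geq\deg_Hv$. Attach $c_v+1-\deg_Hv$ leaves to each vertex $v$. The resulting tree $T$ has $G(T)$ proportional to $H$.

Finally, suppose $H$ is a tree with one loop, at the vertex $u$. Take two copies of the tree, and join the two copies of $u$ by an edge of weight $K(u,u)$. This is a weighted tree having $H/2$ as a quotient, so the previous case applies.
\end{proof}

\subsection{Planar right-angled Coxeter groups}

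Let $\Gamma$ be a triangle-free planar graph on $n$ vertices whose right-angled Coxeter group $W_\Gamma$ has quadratic divergence. The graphs $\Gamma_k$, $k\geq4$, with which the construction in \cite{Beh} begins are examples. For a set $J$ of vertices, write $W_J$ for the subgroup it generates.

By Dani and Thomas \cite{DT}, $\Gamma$ is a $\mathcal{CFS}$ graph and is not a join. Nguyen and Tran \cite{NT} show that $W_\Gamma$ is then the fundamental group of a finite tree of groups, called the \emph{visual decomposition tree}, of the following form. The group of a vertex $v$ is $W_{P_v}\times W_{J_v}$, where $P_v$ is a pair of non-adjacent vertices of $\Gamma$ and $J_v$ is the set of their common neighbors, with $m_v=|J_v|\geq3$. The group of an edge $vw$ is $W_{P_v}\times W_{P_w}$. The planar embedding orders $J_v$ cyclically, and the sets $P_w$, for $w$ adjacent to $v$, are distinct consecutive pairs in $J_v$.

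Let $G(\Gamma)$ be this tree, with $Q=0$ and with
\[
K(v,w)=\frac1{(m_v-2)(m_w-2)}
\]
on each edge. Color $v$ white if it has $m_v$ neighbors in the tree, and black otherwise.

\begin{cor}\label{cor:racg}
Let $\Gamma$ and $\Gamma'$ be triangle-free planar graphs whose right-angled Coxeter groups have quadratic divergence. Then $W_\Gamma$ and $W_{\Gamma'}$ are commensurable if and only if $\min G(\Gamma)$ and $\min G(\Gamma')$ are proportional.
\end{cor}

\begin{proof}
View $W_{J_v}$ as the reflection orbifold group of a $2m_v$--gon in which every other side is a mirror. The remaining sides correspond to the consecutive pairs in $J_v$. Multiply each polygon by an interval with mirrored ends, and glue the products along squares according to the tree. This gives a $3$--dimensional reflection orbifold with group $W_\Gamma$.

The commutator subgroup of $W_\Gamma$ corresponds to a cover $M$ of degree $2^n$, which is a standard graph manifold. It has $2^{n-m_v-2}$ pieces over $v$, each with the color of $v$. The base of each has Euler characteristic $-2^{m_v-1}(m_v-2)$, and has $2^{m_v-2}$ boundary circles for each consecutive pair. All gluings interchange base and fiber, so $|p_e|=1$ and all charges vanish.

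Group the pieces of $M$ according to the vertex of the tree below them, and use uniform weights. This partition is balanced, with
\[
\bar K(v,w)=\frac{2^{m_v-2}\cdot2^{m_w+2-n}}{2^{m_v-1}(m_v-2)\cdot2^{m_w-1}(m_w-2)}=\frac{2^{2-n}}{(m_v-2)(m_w-2)}
\]
on each edge. So $G(M)$ has a quotient proportional to $G(\Gamma)$. A leaf of the tree is black, so $M$ has boundary, and Theorem~\ref{thm:groups}(2) applies.
\end{proof}

Corollaries~\ref{cor:trees} and~\ref{cor:racg} use the same invariant, so together they determine which right-angled Artin groups are commensurable to a given $W_\Gamma$. The question of whether there is any such group is \cite[Question~3.1]{Beh}. For the present graphs it was answered by Dani and Levcovitz \cite{DL}: there is one exactly when every vertex of $G(\Gamma)$ is black. The argument for Corollary~\ref{cor:raag} gives another proof of their result.

\section{Further questions}

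Our argument depends on the fact that the degree of a cover along a Seifert fiber can be chosen freely. A hyperbolic piece offers no such freedom unless it is arithmetic, and in that case the available degrees are governed by its commensurator.

\begin{question}
Is there a computable minimal model for the commensurability class of an arbitrary non-geometric $3$--manifold?
\end{question}

For a right-angled Artin group defined by a chordal graph, the natural substitute for $K$ is a multilinear form indexed by cliques. For general graphs one must also account for rigid pieces, such as those coming from long induced cycles.

\begin{question}
Does Corollary~\ref{cor:trees} extend to chordal graphs? Is commensurability decidable for all right-angled Artin groups, or for all right-angled Coxeter groups of quadratic divergence?
\end{question}

\end{document}
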